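\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\ball}{{\mathcal B}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\title[The $L^1$ norm of Hecke eigenfunctions]{Lower bounds for the $L^1$ norm of Hecke eigenfunctions: arithmetic hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $L^2$-normalised Hecke--Maass form of frequency $\lambda$ on a compact arithmetic hyperbolic $3$-manifold has $L^1$ norm $\lambda^{-o(1)}$, and that its mass on any set of volume $\lambda^{-\delta}$ tends to zero. The exponent in the $L^1$ bound is best possible. The results are unconditional, and hold on the compact congruence quotients attached to quaternion algebras over any number field.

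The proof replaces the form by the square root of its local mass. If the mass were concentrated, this auxiliary function would force the existence of many automorphic $L$-functions with a zero very near $1$, contradicting a log-free zero density estimate.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $X$ be a compact Riemannian manifold of dimension $d$, with its volume scaled to be $1$, and let $\phi$ satisfy
\begin{equation}\label{eigen}
\Delta\phi+\lambda^2\phi=0, \qquad \int_X|\phi|^2=1 .
\end{equation}
If the mass $|\phi|^2$ is spread evenly over a set of volume $v$, then $\|\phi\|_1=\sqrt v$. So the $L^1$ norm, which is at most $1$, measures how much of $X$ the eigenfunction really occupies. In negative curvature Berry's random wave model \cite{Berry} predicts that $\|\phi\|_1\gg1$, whereas the general lower bounds lose a power of $\lambda$. Our object is to remove this power for Hecke--Maass forms on compact arithmetic hyperbolic $3$-manifolds.

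It costs nothing to work a little more generally. Let $B$ be a division quaternion algebra over a number field $F$, let $G=B^\times/F^\times$ as an algebraic group, and put
$$
X:=G(F)\backslash G(\A)/K, \qquad K=K_\infty K_f .
$$
Here $\A$ is the adele ring of $F$, while $K_\infty$ is a maximal compact subgroup of $G_\infty=G(F\otimes{\mathbb R})$ and $K_f$ is a compact open subgroup of $G(\A_f)$. Then $X$ is a finite union of compact quotients (possibly orbifolds) of
$$
S:=G_\infty/K_\infty=({\mathbb H}^2)^a\times({\mathbb H}^3)^b ,
$$
and we assume that $d=2a+3b>0$. Hyperbolic $3$-manifolds arise when $F$ has one complex place and $B$ ramifies at all the real places. We give $X$ the probability measure induced by Haar measure. Fix a finite set $\Sigma$ of primes, outside which $B$ splits, such that $K_f=K_\Sigma\times\prod_{\p\notin\Sigma}\PGL_2({\mathcal O}_\p)$. For $\p\notin\Sigma$ the Hecke operator $T_\p$ is $N\p^{-1/2}$ times the sum over the $N\p+1$ neighbours of a point. A {\em Hecke--Maass form} is a solution of \eqref{eigen} that is an eigenfunction of all these $T_\p$. Throughout, constants may depend on $F$, $B$, $K$ and $\Sigma$, but never on $\phi$.

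\begin{theorem}\label{maass}
There are constants $C,c>0$ with the following property. Let $\phi$ be a Hecke--Maass form on $X$ with $\lambda$ sufficiently large, and put $\delta_0=C\log\log\log\lambda/\log\log\lambda$. Then
$$
\int_X|\phi|\ge\lambda^{-\delta_0}.
$$
Moreover, if $\delta_0\le\delta\le1$ and $Z\subset X$ is any measurable set of volume at most $\lambda^{-\delta}$, then
$$
\int_Z|\phi|^2\ll(\log\lambda)^{-c\delta}.
$$
\end{theorem}

On any compact manifold one has $\|\phi\|_1\gg\lambda^{-(d-1)/4}$, as Sogge and Zelditch \cite{SZ} deduced from Sogge's $L^p$ estimates \cite{Sogge}, and this is sharp on the sphere. Blair and Sogge \cite{BS} gained a power of $\log\lambda$ in non-positive curvature. For Hecke--Maass forms on compact arithmetic $3$-manifolds, Hou \cite{Hou} obtained a power saving in the $L^p$ bounds for $2<p<4$, which improves the general bound $\lambda^{-1/2}$ by a small power. On the modular surface Ki \cite{Ki} proved that $\|\phi\|_4\ll\lambda^\epsilon$, and then $\|\phi\|_1\gg\lambda^{-\epsilon}$ follows from H\"older's inequality. The main interest of Theorem \ref{maass} is therefore in dimension $d\ge3$. On $3$-manifolds, to our knowledge, no bound $\|\phi\|_p\ll\lambda^\epsilon$ is available for any $p>2$, and the exponent of the $L^1$ norm had not been determined. In fact the random wave model is known to fail there for large $p$: Rudnick and Sarnak \cite{RS} found Hecke--Maass forms whose supremum is as large as $\lambda^{1/2}$ (see also Mili\'cevi\'c \cite{Mil}). Theorem \ref{maass} shows that all peaks of polynomial height together carry a vanishing proportion of the mass. We do not prove the full prediction $\|\phi\|_1\gg1$.

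The Laplace equation plays almost no part in the argument. By a {\em Hecke eigenfunction} we mean any continuous function $\phi$ on $G(F)\backslash G(\A)$, of $L^2$ norm $1$, which for each $\p\notin\Sigma$ is right invariant under $\PGL_2({\mathcal O}_\p)$ and is an eigenfunction of $T_\p$. It may have any weight, and any level supported on $\Sigma$. Its {\em mass density} on $X$ is
$$
\mu(x):=\int_K|\phi(xk)|^2\,dk ,
$$
where $K$ has measure $1$. We lift functions on each component of $X$ to $S$, and let $M_tg(x)$ denote the average of $g$ over the ball $\ball(x,t)\subset S$. Write $\mu_t:=M_t\mu$.

\begin{theorem}\label{general}
There are constants $C,c>0$ with the following property. Let $r>0$ be sufficiently small, put $\ell=\log(1/r)$, and suppose that $C\log\log\ell/\log\ell\le\delta\le1$. Then the mass density of every Hecke eigenfunction satisfies
\begin{equation}\label{tail}
\int_{\{x\in X\,:\,\mu_r(x)\ge r^{-\delta}\}}\mu\ \ll\ \ell^{-c\delta}.
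\end{equation}
Further, any weak limit of such measures $\mu(x)dx$ vanishes on every Borel set of Hausdorff dimension less than $d$.
\end{theorem}

The use of Hecke operators to prevent concentration began with Rudnick and Sarnak \cite{RS}. Bourgain and Lindenstrauss \cite{BL}, and then Silberman and Venkatesh \cite{SV}, bounded the mass of small tubes by a positive power of their width, which gives a positive lower bound for the dimension. For Hecke--Maass forms the weak limits are known to be uniform, by the work of Lindenstrauss \cite{Lin} and of Shem-Tov and Silberman \cite{SS}. Those equidistribution theorems concern fixed sets, and do not rule out a sparse set that varies with $\phi$ and is itself well distributed. Theorem \ref{general} gives the full dimension $d$, uniformly at every small scale.

The proofs rest on three propositions. First we replace $\phi$ by a non-negative auxiliary function which sees only one scale $s$. Let $\theta(t)=\min(1,\max(0,3-t))$, and define
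\begin{equation}\label{aux}
f_s(x):=\Big(s^{-d}\int_S\theta\Big(\frac{\dist(x,y)}{s}\Big)^2\mu(y)\,dy\Big)^{1/2}.
\end{equation}
Put also $U_\p:=T_\p+T_\p^2-1$.

\begin{proposition}\label{super}
For $0<s\le1$ the function $f_s$ is Lipschitz, with $\|f_s\|_2\ll1$ and $\|\nabla f_s\|_2\ll1/s$. For every $\p\notin\Sigma$ we have $U_\p f_s\ge f_s$ at all points of $X$.
\end{proposition}

Inequalities of this type underlie \cite{BL} and \cite{SV}, and the simultaneous use of $T_\p$ and $T_\p^2-1$ is taken from Iwaniec and Sarnak \cite{IS}. In the earlier work one proceeds by counting how often the Hecke translates of a small set intersect. We shall instead expand $f_s$ spectrally.

Fix an orthonormal basis $(\psi_j)$ of $L^2(X)$, each member of which lies in an irreducible automorphic representation. Then $\psi_j$ is an eigenfunction of every $T_\p$, and $\Delta\psi_j+\nu_j^2\psi_j=0$ for some {\em frequency} $\nu_j\ge0$. Fix a smooth function $W\ge0$, supported in $[1,2]$ and not identically zero. For large $P$ put
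\begin{equation}\label{amp}
U:=\sum_\p w_\p U_\p, \qquad w_\p:=\frac1{H}\frac{\log N\p}{N\p}W\Big(\frac{\log N\p}{\log P}\Big),
\end{equation}
where $H$ is chosen so that $\sum_\p w_\p=1$. The prime ideal theorem gives $H\asymp\log P$. Write $U\psi_j=a_j\psi_j$.

\begin{proposition}\label{spectrum}
There is a constant $C_1\ge1$ with the following property. Let $P$ be large, let $u\ge2$, and suppose that $(\log P)^{-1/2}\le\eta\le1/u$. Then there is a set ${\mathcal E}$ of at most $\eta^{-C_1u}$ real numbers such that, whenever $0<\nu_j\le P^u$,
$$
a_j\ll u, \qquad\text{and}\qquad a_j\ll\eta\ \text{ if }\ \nu_j\notin{\mathcal E}.
$$
\end{proposition}

The main input here is the log-free zero density estimate of Thorner and Zaman \cite{TZ}, which we apply in the manner of Gallagher \cite{Gal}.

Now $Uf_s\ge f_s$, and the locally constant functions contribute only $O(P^2)$ to $Uf_s$. Much larger values of $f_s$ must therefore be accounted for by the frequencies in ${\mathcal E}$. Frequencies far above $1/s$ hardly occur in $f_s$, and those far below $1/s$ vary too slowly to produce a sharp peak. This leads to our third proposition.

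\begin{proposition}\label{step}
Let $P,u,\eta$ and ${\mathcal E}$ be as in Proposition \ref{spectrum}. Suppose that
\begin{equation}\label{conditions}
R\ge\max(12,\eta^{-2}), \qquad RP^{2-u}\le s\le1/R,
\end{equation}
and that ${\mathcal E}$ does not meet $[1/(R^2s),R/s]$. Then the set
$$
{\mathcal J}(s):=\{x\in X:\ \mu_s(x)\ge P^5\ \text{ and }\ \mu_s(x)\ge\eta^{-4}\mu_{Rs}(x)\}
$$
satisfies $\int_{{\mathcal J}(s)}\mu\ll\eta^2$.
\end{proposition}

Theorem \ref{general} follows by adding up the increments of $\log\mu_s$ over many scales, much as in the method of local entropy averages of Hochman and Shmerkin \cite{HS}. It is essential that the density estimate be log-free, because there must be fewer exceptional frequencies than scales. Our argument also needs $X$ to be compact. On an Eisenstein series the eigenvalue of $T_\p^2-1$ typically has mean $1$ over the primes, and so Proposition \ref{spectrum} would fail in the presence of cusps.

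\section{Connecting the mass to the Hecke operators: Proof of Proposition \ref{super}}

\noindent We first record some properties of ball averages, which will be used freely. For $0<t\le4$ a ball of radius $t$ in $S$ has volume $\asymp t^d$, and it covers each point of $X$ a bounded number of times. The operator $M_t$ is self-adjoint on $L^2(X)$, preserves positivity, and fixes the constants. In particular $\int_X\mu_t=1$.

\begin{lemma}\label{sparse}
Let $0<t\le1$, and let $Z\subset X$ be a measurable set with $M_t1_Z\le\kappa$ everywhere. Then every smooth function $g$ on $X$ satisfies
$$
\|g1_Z\|_2\le\sqrt\kappa\,\|g\|_2+t\|\nabla g\|_2 .
$$
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and self-adjointness,
$$
\int_Z|M_tg|^2\le\int_ZM_t(|g|^2)=\int_X|g|^2M_t1_Z\le\kappa\|g\|_2^2 .
$$
Next regard $g$ as a function on $G(F)\backslash G(\A)$. Then $M_tg$ is an average of the right translates $g(\,\cdot\,\exp Y)$, where $Y$ runs over tangent vectors to $S$ at the base point with $|Y|\le t$. We have
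$$
|g(x\exp Y)-g(x)|\le t\int_0^1|\nabla g|(x\exp vY)\,dv ,
$$
and right translation preserves the measure. Hence $\|g-M_tg\|_2\le t\|\nabla g\|_2$, and the triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{super}]
Since $f_s^2\ll\mu_{3s}$, we have $\|f_s\|_2\ll1$. If $\dist(x,x')\le s$, then the triangle inequality in $L^2(S,\mu(y)dy)$ gives
$$
|f_s(x)-f_s(x')|\le\frac{\dist(x,x')}{s}\Big(s^{-d}\int_{\ball(x,4s)}\mu\Big)^{1/2}.
$$
Thus $f_s$ is Lipschitz and $|\nabla f_s|^2\ll s^{-2}\mu_{4s}$ almost everywhere, so that $\|\nabla f_s\|_2\ll1/s$.

For the last assertion, observe that \eqref{aux} may be written as
$$
f_s(x)=\Big(\int_{G_\infty\times K_\Sigma}|\phi(xh)|^2\,dm(h)\Big)^{1/2},
$$
where $m$ is a finite positive measure that does not depend on $x$. Let $Tg(x)=\sum_ic_ig(xh_i)$ be a Hecke operator at $\p$, with $h_i\in G(F_\p)$ and all $c_i\ge0$, and suppose that $T\phi=\tau\phi$. The $h_i$ commute with $G_\infty\times K_\Sigma$, and so Minkowski's inequality gives
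\begin{equation}\label{mink}
|\tau|f_s(x)=\Big(\int\Big|\sum_ic_i\phi(xh_ih)\Big|^2dm(h)\Big)^{1/2}\le\sum_ic_if_s(xh_i)=Tf_s(x).
\end{equation}
This applies to $T_\p$. It also applies to $T_\p^2-1=(A_2+1)/N\p$, where $A_2$ is the sum over the points at distance $2$ in the Hecke tree. So if $T_\p\phi=\tau\phi$, then
$$
U_\p f_s\ge(|\tau|+|\tau^2-1|)f_s .
$$
The factor on the right is at least $1$. This is clear if $|\tau|\ge1$, and otherwise it is at least $|\tau|+1-|\tau|^2\ge1$.
\end{proof}

The same description shows that $U_\p$ is a combination of translations, with non-negative coefficients summing to at most $5N\p$. Therefore
\begin{equation}\label{trivial}
\|Ug\|_2\le5P^2\|g\|_2, \qquad\text{and}\qquad \|Ug\|_\infty\le5P^2\|g\|_\infty .
\end{equation}

\section{Estimates for sums over primes}

\noindent Let ${\mathcal F}(Q)$ be the set of cuspidal automorphic representations $\sigma$ of $\GL_n(\A)$, with $1\le n\le3$, that have central character of finite order, are unramified at the primes outside $\Sigma$, and have analytic conductor at most $Q$. We exclude the trivial character, so that each $L(s,\sigma)$ is entire. In this section $s$ is a complex variable. Write $\lambda_\sigma({\mathfrak n})$ and $\Lambda_\sigma({\mathfrak n})$ for the coefficients of $L(s,\sigma)$ and $-L'/L(s,\sigma)$.

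We use the standard analytic properties of $L(s,\sigma)$ and $L(s,\sigma\times\tilde\sigma)$, for which see \cite[Chapter 5]{IK}. The latter function has a simple pole at $1$, and analytic conductor $Q^{O(1)}$ by \cite{BH}. We also use the bound towards the Ramanujan conjecture with exponent $\frac12-\frac1{n^2+1}\le\frac25$, which holds at all places \cite{LRS, MS}. Thus
\begin{equation}\label{raman}
|\Lambda_\sigma(\p^k)|\le3N\p^{2k/5}\log N\p ,
\end{equation}
and the trivial zeros of $L(s,\sigma)$ have real part at most $2/5$. Finally, the log-free zero density estimate of Thorner and Zaman \cite{TZ} gives a constant $C_2$ such that
\begin{equation}\label{density}
\sum_{\sigma\in{\mathcal F}(Q)}\#\{\rho:\ L(\rho,\sigma)=0,\ \re\rho>\beta,\ |\operatorname{Im}\rho|\le1\}\ll Q^{C_2(1-\beta)},
\end{equation}
uniformly for $Q\ge2$ and $\frac12\le\beta\le1$. All these results are unconditional.

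Our first lemma is a standard form of Linnik's density lemma (compare \cite{ST}).

\begin{lemma}\label{linnik}
Let $Q\ge2$, $\sigma\in{\mathcal F}(Q)$ and $0<y\le\frac12$. Then $L(s,\sigma)$ has $O(1+y\log Q)$ zeros in the disc $|s-1|\le y$.
\end{lemma}

\begin{proof}
In the Hadamard expansion for $L(s,\sigma\times\tilde\sigma)$ we may discard the zeros by positivity, which gives
$$
-\frac{L'}{L}(1+y,\sigma\times\tilde\sigma)\le\frac1y+O(\log Q).
$$
For $\p\notin\Sigma$ we have $\Lambda_{\sigma\times\tilde\sigma}(\p^k)=|\Lambda_\sigma(\p^k)|^2/\log N\p$, and hence $2|\Lambda_\sigma(\p^k)|\le\log N\p+\Lambda_{\sigma\times\tilde\sigma}(\p^k)$. The primes of $\Sigma$ contribute $O(1)$ to each logarithmic derivative. So $L'/L(1+y,\sigma)\ll1/y+\log Q$, and the Hadamard expansion for $L(s,\sigma)$ yields
$$
\sum_\rho\re\frac1{1+y-\rho}\ll\frac1y+\log Q ,
$$
where $\rho$ runs over the non-trivial zeros. Every term is positive, and each zero in the disc contributes at least $1/(4y)$.
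\end{proof}

Let $\beta_\sigma$ denote the largest real part of a zero of $L(s,\sigma)$ in the disc $|s-1|\le\frac12$, with $\beta_\sigma=\frac12$ if there is no such zero.

\begin{lemma}\label{primes}
Let $P$ be large, let $Q\ge P$, and let $w_\p$ be as in \eqref{amp}. For every $\sigma\in{\mathcal F}(Q)$,
$$
\sum_\p w_\p\lambda_\sigma(\p)\ll\frac{\log Q}{\log P}\Big(P^{\beta_\sigma-1}+\frac1{\log P}\Big).
$$
\end{lemma}

\begin{proof}
Put $\tilde W(z)=\int W(y)e^{zy}dy$. Integration by parts gives $\tilde W(z)\ll e^{\re z}(1+|z|)^{-2}$ for $\re z\le0$. By Mellin inversion and a contour shift to the left, we have the explicit formula
\begin{equation}\label{explicit}
\frac1{\log P}\sum_{\mathfrak n}\frac{\Lambda_\sigma({\mathfrak n})}{N{\mathfrak n}}W\Big(\frac{\log N{\mathfrak n}}{\log P}\Big)=-\sum_\rho\tilde W\big((\rho-1)\log P\big),
\end{equation}
where now $\rho$ runs over all zeros, including the trivial ones. By \eqref{raman}, the terms ${\mathfrak n}=\p^k$ with $k\ge2$ contribute $O(P^{-1/10})$ to the left side. The remaining terms equal $(H/\log P)\sum_\p w_\p\lambda_\sigma(\p)$.

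For $Y\ge1$ there are $O(Y\log(QY))$ zeros with $|\rho-1|\le Y$. Therefore the zeros with $|\rho-1|>\frac12$ contribute $O(\log Q/(\log P)^2)$ to the right side of \eqref{explicit}. Splitting the others dyadically according to the size of $|\rho-1|\log P$, and using Lemma \ref{linnik}, we see that they contribute
$$
\ll P^{\beta_\sigma-1}\sum_{k\ge0}4^{-k}\Big(1+2^k\frac{\log Q}{\log P}\Big)\ll P^{\beta_\sigma-1}\frac{\log Q}{\log P}.
$$
Since $H\asymp\log P$, this proves the lemma.
\end{proof}

\section{Counting exceptional frequencies: Proof of Proposition \ref{spectrum}}

\noindent Suppose that $0<\nu_j\le P^u$. One-dimensional representations give locally constant functions on $X$, so the representation containing $\psi_j$ is infinite-dimensional. By the Jacquet--Langlands correspondence \cite{JL} it transfers to a cuspidal representation $\pi$ of $\GL_2(\A)$ with trivial central character, having the same local component wherever $B$ splits. Let $\Ad\pi$ be the adjoint lift of Gelbart and Jacquet \cite{GJ}. Since $\lambda_{\Ad\pi}(\p)=\lambda_\pi(\p)^2-1$ for $\p\notin\Sigma$, we have
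\begin{equation}\label{aj}
a_j=\sum_\p w_\p\lambda_\pi(\p)+\sum_\p w_\p\lambda_{\Ad\pi}(\p).
\end{equation}

If $\pi$ is not dihedral then $\Ad\pi$ is cuspidal on $\GL_3$. If $\pi$ is dihedral there are two possibilities. Either $\Ad\pi$ is a sum of three non-trivial quadratic characters, or $\Ad\pi=\chi\boxplus\pi'$, where $\chi$ is a non-trivial quadratic character and $\pi'$ is cuspidal on $\GL_2$ with central character $\chi$. We say that $\pi$ and the cuspidal summands of $\Ad\pi$ are {\em attached} to $\psi_j$. We need three facts about them.

First, they all belong to ${\mathcal F}(Q)$ with $Q=P^{C_3u}$, for a suitable constant $C_3\ge1$. Indeed, the finite conductor of $\pi$ is bounded because $\psi_j$ is fixed by $K_f$, and then that of $\Ad\pi$ is bounded by \cite{BH}. The archimedean parameters are $O(1+\nu_j)$.

Second, the attached characters are quadratic and unramified at the primes outside $\Sigma$, so they lie in a fixed finite set. For these, $\beta_\sigma$ is bounded away from $1$.

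Third, any attached representation of $\GL_2$ or $\GL_3$ determines $\nu_j$, once we know which of the roles $\pi$, $\pi'$ or $\Ad\pi$ it plays. For in each case it determines $\Ad\pi$. At an archimedean place where $B$ splits, $\pi$ is spherical with some parameters $\pm it$, and $\Ad\pi$ has parameters $0,\pm2it$. So $\Ad\pi$ determines each $t^2$, and hence the Laplace eigenvalue.

Call $\sigma\in{\mathcal F}(Q)$ {\em exceptional} if $P^{\beta_\sigma-1}>\eta^2$. Since $\eta^2\ge1/\log P$ and $P$ is large, no attached character is exceptional. Applying \eqref{density} with $\beta$ defined by $P^{\beta-1}=\eta^2$, we find that there are $O(\eta^{-2C_2C_3u})$ exceptional $\sigma$. Let ${\mathcal E}$ consist of those frequencies $\nu_j\in(0,P^u]$ for which an exceptional representation is attached to $\psi_j$. Each exceptional representation accounts for at most three elements of ${\mathcal E}$. As $\eta^{-u}\ge4$, we may absorb the implied constant and conclude that $|{\mathcal E}|\le\eta^{-C_1u}$.

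Finally we apply Lemma \ref{primes} to the at most four representations attached to $\psi_j$. By \eqref{aj} we always have $a_j\ll u$, and if $\nu_j\notin{\mathcal E}$ then
$$
a_j\ll u\Big(\eta^2+\frac1{\log P}\Big)\ll u\eta^2\le\eta . \eqno\qed
$$

\section{Comparing two scales: Proof of Proposition \ref{step}}

\noindent Write $f=f_s$ and $t=Rs/4$, so that $3s\le t\le1$. Let $Z$ be the set of points of $X$ at distance less than $s$ from ${\mathcal J}(s)$. Since $M_s1_Z=1$ on ${\mathcal J}(s)$, and $\mu_s\ll f^2$, we have
$$
\int_{{\mathcal J}(s)}\mu\le\int_X\mu\,M_s1_Z=\int_Z\mu_s\ll\|f1_Z\|_2^2 .
$$
So it suffices to prove that $\|f1_Z\|_2\ll\eta$. We begin by showing that $Z$ is sparse at the scale $t$.

\begin{lemma}\label{porous}
We have $f\gg P^{5/2}$ on $Z$, and $M_t1_Z\ll\eta^4$ on $X$.
\end{lemma}

\begin{proof}
We lift everything to $S$. Given $y\in Z$, choose $x\in{\mathcal J}(s)$ with $\dist(x,y)<s$. Then $\ball(x,s)\subset\ball(y,2s)$, and so
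\begin{equation}\label{large}
f(y)^2\gg\mu_s(x)\ge\max\big(P^5,\eta^{-4}\mu_{Rs}(x)\big).
\end{equation}
This gives the first assertion.

For the second, consider a ball $\ball(z,t)$ that meets $Z$, and put $I=\int_{\ball(z,2t)}\mu$. Let $y\in Z\cap\ball(z,t)$, and let $x$ be as above. Then
$$
\ball(x,s)\subset\ball(z,2t)\subset\ball(x,Rs).
$$
The first inclusion shows that $I>0$, and the second, with \eqref{large}, that $f(y)^2\gg\eta^{-4}t^{-d}I$. On the other hand \eqref{aux} and Fubini's theorem give
$$
\int_{\ball(z,t)}f^2\ll\int_{\ball(z,t+3s)}\mu\le I .
$$
It follows that $Z\cap\ball(z,t)$ has volume $O(\eta^4t^d)$.
\end{proof}

Now expand $f$ in the basis $(\psi_j)$, and write $f=g_0+g_1+g_2+g_3+g_4$, where the five pieces contain respectively the frequencies in
$$
\{0\},\qquad \Big(0,\frac1{R^2s}\Big),\qquad \Big[\frac1{R^2s},\frac Rs\Big],\qquad \Big(\frac Rs,P^u\Big],\qquad (P^u,\infty).
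$$
Note that $R/s\le P^{u-2}$ by \eqref{conditions}. Proposition \ref{super} shows that each $\|g_i\|_2\ll1$, and that
$$
\sum_j\nu_j^2|\langle f,\psi_j\rangle|^2=\|\nabla f\|_2^2\ll s^{-2}.
$$
Hence $\|g_3\|_2\ll1/R$, and $\|g_4\|_2\ll1/(sP^u)\le1/(RP^2)$.

No frequency of $g_2$ lies in ${\mathcal E}$. Using Proposition \ref{spectrum} for $g_2$ and $g_3$, and \eqref{trivial} for $g_4$, we get
\begin{equation}\label{high}
\|U(g_2+g_3+g_4)\|_2\ll\eta+\frac uR+\frac1R\ll\eta ,
\end{equation}
since $u\le1/\eta$ and $R\ge\eta^{-2}$. Next, Proposition \ref{spectrum} gives $\|Ug_1\|_2\ll u$ and $\|\nabla Ug_1\|_2\ll u/(R^2s)$. So by Lemmas \ref{sparse} and \ref{porous},
\begin{equation}\label{low}
\|(Ug_1)1_Z\|_2\ll u\eta^2+\frac uR\ll\eta .
\end{equation}
Lastly $g_0$ is constant on each of the finitely many components of $X$, so $\|g_0\|_\infty\ll1$, and $\|Ug_0\|_\infty\ll P^2$ by \eqref{trivial}. As $P$ is large, Lemma \ref{porous} shows that $|Ug_0|\le f/2$ on $Z$.

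Averaging the inequality of Proposition \ref{super} with the weights $w_\p$ gives $f\le Uf$. Consequently, almost everywhere on $Z$,
$$
\tfrac12f\le|Ug_1|+|U(g_2+g_3+g_4)| .
$$
By \eqref{high} and \eqref{low} we obtain $\|f1_Z\|_2\ll\eta$, as required. \qed

\section{The case of general Hecke eigenfunctions: Proof of Theorem \ref{general}}

\noindent We take $C=80C_1$, and choose
$$
P=r^{-\delta/10},\qquad u=\frac{20}{\delta},\qquad \eta=\ell^{-\delta/(80C_1)},\qquad R=e^{\sqrt\ell}.
$$
The scales will be $s_i=R^ir$ for $0\le i\le J$, where $J=\lfloor\sqrt\ell\rfloor$. Thus $s_0=r$ and $1/R<s_J\le1$.

{\em Checking the parameters.} Since $\ell$ is large, our lower bound on $\delta$ gives
$$
\log(1/\eta)\ge\log\log\ell\ge\log u ,
$$
so that $\eta\le1/u$. Also $\eta\ge\ell^{-1/80}$ and $\log P=\delta\ell/10\ge\ell/\log\ell$. So Proposition \ref{spectrum} applies, and provides a set ${\mathcal E}$ with
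$$
|{\mathcal E}|\le\eta^{-C_1u}=\ell^{1/4}.
$$
Since $P^{2-u}\le r^{9/5}$, the conditions \eqref{conditions} hold for $s=s_i$ whenever $0\le i<J$. Call such an index $i$ {\em bad} if ${\mathcal E}$ meets $[1/(R^2s_i),R/s_i]$, and {\em good} otherwise. Each element of ${\mathcal E}$ lies in at most four of these intervals, so there are at most $4\ell^{1/4}$ bad indices.

{\em Applying Proposition \ref{step}.} Put
$$
h_i(x):=\log\max\big(1,P^{-5}\mu_{s_i}(x)\big).
$$
We have $\mu_{s_J}\ll R^d$, which is much smaller than $P^5$, and so $h_J=0$. Since $\mu_{s_i}\ll R^d\mu_{s_{i+1}}$, we have everywhere
$$
h_i-h_{i+1}\le d\sqrt\ell+O(1).
$$
Outside ${\mathcal J}(s_i)$, either $h_i=0$ or $\mu_{s_i}<\eta^{-4}\mu_{s_{i+1}}$, and in both cases $h_i-h_{i+1}\le4\log(1/\eta)$. Thus for a good index, Proposition \ref{step} gives
$$
\int_X(h_i-h_{i+1})\mu\le4\log(1/\eta)+O(\eta^2\sqrt\ell).
$$
For a bad index the same integral is at most $O(\sqrt\ell)$. Summing over $0\le i<J$, and recalling that $\eta\ge\ell^{-1/80}$, we find that
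$$
\int_Xh_0\,\mu\ll\sqrt\ell\log(1/\eta)+\eta^2\ell+\ell^{3/4}\ll\eta^2\ell .
$$
Now $h_0\ge0$, and $h_0\ge\delta\ell/2$ wherever $\mu_r\ge r^{-\delta}$, because $P^5=r^{-\delta/2}$. So the left side of \eqref{tail} is $\ll\eta^2/\delta\ll u\eta^2\le\eta$. This proves \eqref{tail} with $c=1/(80C_1)$.

{\em Passing to the limit.} Let $\mu_\infty$ be a weak limit of the measures $\mu(x)dx$, and let $Z$ be a Borel set of Hausdorff dimension less than $d-3\delta$, for some fixed $0<\delta<1$. Put $r_k=\exp(-(1+\delta/d)^k)$. Given a large $k_0$, cover $Z$ by countably many open balls, with radii $t_i\le r_{k_0}$ satisfying $\sum_it_i^{d-3\delta}\le1$. For $k\ge k_0$, the number of these balls with $r_{k+1}<t_i\le r_k$ is at most
$$
r_{k+1}^{-(d-3\delta)}\le r_k^{-(d-2\delta)}.
$$
Enlarge each of them to have radius $r_k$, and let $V_k$ be their union.

Consider any mass density $\mu$. If one of the enlarged balls contains a point at which $\mu_{2r_k}<(2r_k)^{-\delta}$, then it has mass $O(r_k^{d-\delta})$. The other balls lie inside the set that appears in \eqref{tail} with $r=2r_k$. Hence
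$$
\int_{V_k}\mu\ll r_k^\delta+(1+\delta/d)^{-c\delta k}.
$$
As $V_k$ is open, $\mu_\infty(V_k)$ obeys the same bound. Summing over $k\ge k_0$ and letting $k_0\to\infty$, we conclude that $\mu_\infty(Z)=0$. \qed

\section{The case of Hecke--Maass forms: Proof of Theorem \ref{maass}}

\noindent Here $\mu=|\phi|^2$, and we take $r=\lambda^{-3d}$. Standard elliptic estimates give $\|\phi\|_\infty+\|\nabla\phi\|_\infty\ll\lambda^d$. Therefore $|\mu-\mu_r|\ll r\lambda^{2d}$, and so $|\mu-\mu_r|\le1$ when $\lambda$ is large.

{\em Applying Theorem \ref{general}.} Let $\delta_0\le\delta\le1$, and let $V$ be the set on which $|\phi|^2>\lambda^{\delta/2}$. On $V$ we have
$$
\mu_r\ge\lambda^{\delta/2}-1\ge\lambda^{\delta/4}=r^{-\delta/(12d)}.
$$
If the constant in the definition of $\delta_0$ is large enough, then Theorem \ref{general} applies with $\delta/(12d)$ in place of $\delta$. So for some constant $0<c\le\frac12$,
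\begin{equation}\label{peaks}
\int_V|\phi|^2\ll(\log\lambda)^{-c\delta}.
\end{equation}

{\em Conclusion.} If $Z$ has volume at most $\lambda^{-\delta}$, then $\int_{Z\setminus V}|\phi|^2\le\lambda^{-\delta/2}$. Together with \eqref{peaks}, this proves the second assertion of the theorem. For the first, take $\delta=\delta_0$. The right side of \eqref{peaks} is then a fixed negative power of $\log\log\lambda$, and so for large $\lambda$
$$
\frac12\le\int_{X\setminus V}|\phi|^2\le\lambda^{\delta_0/4}\int_X|\phi| .
$$
Hence $\int_X|\phi|\ge\frac12\lambda^{-\delta_0/4}\ge\lambda^{-\delta_0}$. \qed

\end{document}
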